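\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\D}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\NN}{\mathcal N}
\newcommand{\VV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divv}{div}

\begin{document}
\title[Gradient singularities in three dimensions]{Gradient singularities for elliptic and parabolic equations with four degenerate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the scalar equation $\partial_tu-\divv\nabla\F(Du)=0$, where $\F$ is convex and elliptic outside a compact set $E\subset\R^n$. For convex $E$, continuous functions of $Du$ that vanish on $E$ are known to be continuous. We show that this fails for any set $E$ of four non-coplanar points. The integrand is uniformly convex and smooth outside $E$, and its Hessian is bounded by an arbitrarily small negative power of the distance to $E$. Nevertheless there is a one-homogeneous Lipschitz minimizer that is not of class $C^1$. Hence Lipschitz minimizers of strictly convex functionals need not be $C^1$ in dimension three. Together with a theorem of Mooney, this shows that a finite degeneracy set guarantees $C^1$-regularity of minimizers if and only if it lies in a plane. For the gradient flow in $\R^3$ with a suitable smooth lateral datum, every bounded initial datum leads to a discontinuous gradient in finite time.
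\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

This article concerns the continuity of the gradient of solutions to the scalar parabolic equation
\begin{equation}\label{pde}
\partial_tu-\divv\nabla\F(Du)=0
\end{equation}
and to its stationary counterpart
\begin{equation}\label{ell}
\divv\nabla\F(Du)=0 .
\end{equation}
The function $\F\colon\R^n\to\R$ is convex, so that the solutions of \eqref{ell} are the local minimizers of $\int\F(Du)\,dx$. Ellipticity may fail on a compact set $E$, the \emph{degeneracy set}. The standard example is $\F(\xi)=(|\xi|-1)_+^p$ from congested transport, where $E$ is a ball and the equation carries no information as long as $Du\in E$. One therefore asks whether $\dist(Du,E)$ and the flux $\nabla\F(Du)$ are continuous. If $\F$ is strictly convex, one asks whether $Du$ itself is continuous. We show that in $\R^3$ all three questions have a negative answer for a set $E$ of only four points.

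\subsection{Literature overview}
For convex $E$ the theory is affirmative. Continuity of $\mathcal K(Du)$, for continuous $\mathcal K$ vanishing on $E$, is due to Santambrogio and Vespri \cite{SV} in the plane and to Colombo and Figalli \cite{CF} in all dimensions. Elliptic and parabolic model systems were treated by B\"ogelein, Duzaar, Giova and Passarelli di Napoli \cite{BDGP1,BDGP2}. Strunk \cite{S1,S2} obtained the result for general elliptic and parabolic equations whose integrand vanishes on a bounded convex set.

For non-convex $E$ the answer depends on the dimension. De Silva and Savin \cite{DS} studied whether Lipschitz minimizers of strictly convex functionals are $C^1$. They proved this in the plane in several cases, which include finite $E$ and uniformly convex $\F$. Further planar results are in \cite{LL,LT}. Mooney \cite{M1} proved $C^1$-regularity in every dimension if $E$ is finite and contained in a two-dimensional plane. He also found a singular minimizer in $\R^4$, with $\F$ uniformly convex and $E$ a two-dimensional torus. In $\R^3$, Mooney and Savin \cite{MS} had given a counterexample in which $E$ is the union of two disjoint convex sets, but their integrand is not strictly convex. The strictly convex case in dimension three has remained open, see \cite[Section 3.5]{FR} and the survey \cite{M2}. So has the case of finite $E$ in any dimension $n\ge3$.

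Dimension three is delicate because one-homogeneous solutions of linear uniformly elliptic equations in non-divergence form in $\R^3$ are linear \cite{HNY}; see \cite{GM} for a sharp version. Without uniform ellipticity there is a nonlinear example, due to Martinez-Maure \cite{MM}, whose gradient image has four cusps. On this basis Mooney \cite{M1} proposed that there should be a singular minimizer in $\R^3$ for which $E$ consists of four non-coplanar points.

\subsection{Structure conditions}
We say that $\F$ is \emph{elliptic outside $E$} if
\begin{equation}\label{struct}
\F\in C^1(\R^n)\cap C^\infty(\R^n\setminus E)\ \text{is convex},\qquad \nabla^2\F>0\ \text{in }\R^n\setminus E .
\end{equation}
Our integrands satisfy, in addition,
\begin{equation}\label{growth}
|\zeta|^2\le\langle\nabla^2\F(\xi)\zeta,\zeta\rangle\le C\big(1+\dist(\xi,E)^{-\beta}\big)|\zeta|^2
\qquad\text{for }\xi\notin E,\ \zeta\in\R^n,
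\end{equation}
with $E$ finite and $\beta\in(0,1)$. Such an $\F$ is uniformly convex and belongs to $C^{1,1-\beta}_{\rm loc}(\R^n)$.

\subsection{Definition of weak solution}
We write $\LL_\F v=\divv\nabla\F(Dv)$, in the sense of distributions.

\begin{definition}
A function $v\in W^{1,\infty}_{\rm loc}$ is a weak solution, supersolution or subsolution of \eqref{ell} if $\LL_\F v=0$, $\LL_\F v\le0$ or $\LL_\F v\ge0$, respectively. Under \eqref{growth}, a weak solution of \eqref{pde} in $B_1\times(0,\infty)$ is a function
\[
u\in C^0\big([0,\infty);L^2(B_1)\big)\cap L^2_{\rm loc}\big([0,\infty);W^{1,2}(B_1)\big)
\]
that satisfies \eqref{pde} in the sense of distributions.
\end{definition}

Under \eqref{growth} the field $\nabla\F$ is strongly monotone and has linear growth. Hence the Dirichlet and Cauchy--Dirichlet problems are uniquely solvable, and the comparison principle holds for both.

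\subsection{Main results}

\begin{theorem}\label{main}
Let $n\ge3$ and $\beta\in(0,1)$, and let $E=\{\xi_1,\dots,\xi_4\}\subset\R^n$ consist of four non-coplanar points. There exist $\F$ satisfying \eqref{struct} and \eqref{growth} and a Lipschitz, positively one-homogeneous weak solution $u$ of \eqref{ell} in $\R^n$ such that, for each $i$,
\[
Du=\xi_i\quad\text{on a non-empty open cone with vertex }0 .
\]
None of $Du$, $\nabla\F(Du)$ and $\dist(Du,E)$ is continuous at the origin.
\end{theorem}

By \cite{M1}, Lipschitz solutions of \eqref{ell} are $C^1$ whenever \eqref{struct} holds with a finite set $E$ contained in a two-dimensional plane. Any other finite set contains four non-coplanar points. We thus obtain a characterization.

\begin{corollary}\label{cor}
For a finite set $E\subset\R^n$ the following are equivalent.
\begin{itemize}
\item[(a)] For every $\F$ that is elliptic outside $E$, all Lipschitz solutions of \eqref{ell} are $C^1$.
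\item[(b)] $E$ is contained in a two-dimensional affine plane.
\end{itemize}
\end{corollary}

The function in Theorem \ref{main} is also a stationary solution of \eqref{pde}. Our second theorem shows that the evolution creates such a singularity, even from smooth data.

\begin{theorem}\label{flow}
Let $n=3$, and let $E$ and $\beta$ be as in Theorem \ref{main}. There exist $\F$ satisfying \eqref{struct} and \eqref{growth}, a function $w_0\in C^\infty(\partial B_1)$ and non-empty open cones $\mathcal O_1,\dots,\mathcal O_4$ with the following property. Let $u$ be the weak solution of \eqref{pde} in $B_1\times(0,\infty)$ with lateral datum $w_0$ and any initial datum in $L^\infty(B_1)$. Then there is $T_*<\infty$ such that
\[
u(x,t)=\xi_i\cdot x\qquad\text{for }x\in B_1\cap\mathcal O_i,\quad t\ge T_*,\quad i=1,\dots,4 .
\]
In particular, $Du(\cdot,t)$ and $\nabla\F(Du(\cdot,t))$ are discontinuous at the origin for every $t\ge T_*$.
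\end{theorem}

\subsection{Strategy of the proof}
We construct a one-homogeneous subsolution $w_-$ and supersolution $w_+$ with $w_-\le w_+$, which both equal $x_i:=\xi_i\cdot x$ on an open cone for each $i$. Every function between them is singular. The model is the minimax inequality for a $2\times2$ matrix,
\[
\max\big\{\min\{x_1,x_4\},\min\{x_2,x_3\}\big\}\le\min\big\{\max\{x_1,x_2\},\max\{x_3,x_4\}\big\}.
\]
Minima of supersolutions are supersolutions, so only the convex corners of $w_+$ need attention. Such a corner corresponds to a segment in gradient space. In three dimensions it can be rounded off, with arbitrarily small error, if $\F$ is a sufficiently anisotropic quadratic polynomial near that segment. If each segment carries an affine function that exceeds there the affine functions of all other segments, these polynomials can be merged into one convex function by a regularized maximum. The problem thus becomes one about linear inequalities.

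Finitely many disjoint segments cannot suffice, by De Giorgi's theorem. We use $24$ segments together with self-similar chains of segments, which we call \emph{horns}, converging to the points of $E$. Cutting off the horns gives strict barriers, and these yield Theorem \ref{flow}.

\subsection{Novelties and significance}
Theorem \ref{main} answers the three-dimensional case of the question of De Silva and Savin, and it provides an example with the degeneracy set predicted in \cite{M1}. It also shows that the results of \cite{CF,S2} have no analogue for non-convex $E$, even for finite sets. The theorem is optimal in three respects: it is false for $n=2$ by \cite{DS}, for three points by \cite{M1}, and for $\beta=0$ by De Giorgi's theorem.

The examples of \cite{M1,MS} start from an explicit solution and extend the integrand from its gradient image. Our solution is not explicit, and we do not claim that the function of \cite{MM} is a minimizer. Piecewise linear models were used by Panina \cite{P} to construct saddle functions, a problem in which no integrand has to be found. We leave open whether a strictly convex $\F\in C^2(\R^3)$ can have singular Lipschitz minimizers.

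\subsection{Plan of the paper}
Section \ref{sec:prelim} contains three elementary lemmas. In Section \ref{sec:proof} we state Proposition \ref{barriers} on the barriers and deduce both theorems from it. The horns are constructed in Section \ref{sec:horn} and the piecewise linear barriers in Section \ref{sec:pl}. Section \ref{sec:integrand} combines them to prove Proposition \ref{barriers}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and setting}
\emph{Homogeneous} means positively one-homogeneous. Cones in $x$-space have vertex $0$, and their closures and boundaries are taken in $\R^3\setminus\{0\}$. We often use that a strict inequality between continuous homogeneous functions on a closed cone holds with a margin $c|x|$. The support function of a segment $S=[A,B]$ is $h_S(x)=\max\{A\cdot x,B\cdot x\}$.

The operator $\LL_\F$ does not change if an affine function is added to $\F$. If $J$ is an invertible matrix, $v(x)=\hat v(J^Tx)+\xi_0\cdot x$ and $\hat\F(p)=\F(Jp+\xi_0)$, then
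\begin{equation}\label{inv}
\LL_\F v(x)=(\LL_{\hat\F}\hat v)(J^Tx).
\end{equation}

\subsection{Auxiliary material}

\begin{lemma}[Gluing]\label{glue}
Let $\F\in C^1$ be convex, let $\Omega$ be open and $f\in L^1_{\rm loc}(\Omega)$, and let $(U_j)$ be a locally finite open cover of $\Omega$. Let $g_j$ be continuous on $\overline U_j\cap\Omega$ and locally Lipschitz in $U_j$, with $\LL_\F g_j\le f$ there. Suppose that
\begin{equation}\label{G}
\text{for every $j$ and $x\in\partial U_j\cap\Omega$ there is $i$ with $x\in U_i$ and $g_i(x)<g_j(x)$.}
\end{equation}
Then $g(x)=\min\{g_j(x):x\in U_j\}$ is locally Lipschitz and $\LL_\F g\le f$ in $\Omega$.
\end{lemma}

\begin{proof}
By \eqref{G}, near any $x_0$ the function $g$ is the minimum of the finitely many $g_j$ with $x_0\in U_j$. So it suffices to treat $\min\{g_1,g_2\}$. Let $\chi=\min\{1,(g_2-g_1)_+/\rho\}$ and $0\le\zeta\in C_0^\infty$. Test the two inequalities with $\zeta\chi$ and $\zeta(1-\chi)$ and add. Since $(\nabla\F(Dg_1)-\nabla\F(Dg_2))\cdot D\chi\le0$, we get
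\[
-\int\big(\chi\nabla\F(Dg_1)+(1-\chi)\nabla\F(Dg_2)\big)\cdot D\zeta\,dx\le\int f\zeta\,dx .
\]
Now let $\rho\downarrow0$.
\end{proof}

For finitely many cones and homogeneous functions in $\Omega=\R^3\setminus\{0\}$, compactness shows that \eqref{G} survives perturbations of the $g_j$ that are bounded by a small multiple of $|x|$.

The next lemma has no analogue in the plane.

\begin{lemma}[Rounding a corner]\label{round}
Let $S\subset\R^3$ be a non-degenerate segment, $\theta>0$ and $S^\theta=S+\overline B_\theta$. There exist $c>0$, a homogeneous Lipschitz function $\tilde h_S$, and a smooth convex function $\psi_S\ge0$ with bounded first and second derivatives, such that
\[
|\tilde h_S-h_S|\le\theta|x|,\qquad D\tilde h_S\in S^\theta\ \text{a.e.},
\]
and the following holds. Let $a>0$, and let $Q$ be a quadratic form with $0\le Q\le ca|\xi|^2$. If $\F\in C^1$ and $\F-a\psi_S-Q$ is affine on $S^\theta$, then $\LL_\F\tilde h_S\le-ca/|x|$ in $\R^3$.
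\end{lemma}

\begin{proof}
We may assume that $S$ has endpoints $(\pm l,0,0)$. Write $x=(X,x')\in\R\times\R^2$, put $\vartheta=\theta/5$, and set
\[
R(x)=\sqrt{l^2X^2+\vartheta^2|x'|^2},\qquad \tilde h_S=R-4\vartheta|x'| .
\]
The first two properties follow directly. Let $\mathcal A_0=\operatorname{diag}(l^{-2},\vartheta^{-2},\vartheta^{-2})$. Take for $\psi_S$ a smooth convex function of $\langle\mathcal A_0\xi,\xi\rangle^{1/2}$, affine in this quantity near infinity, that equals $\frac12\langle\mathcal A_0\xi,\xi\rangle$ on $S^\theta$. For small $c$, the Hessian of $\F$ on $S^\theta$ is a constant matrix $\mathcal A$ with $a\mathcal A_0\le\mathcal A\le\frac32a\mathcal A_0$. Both $R$ and $|x'|$ are convex and belong to $W^{2,1}_{\rm loc}$. Hence
\[
\LL_\F\tilde h_S=\operatorname{tr}(\mathcal AD^2\tilde h_S)\le a\Big(\frac3R-\frac4{\vartheta|x'|}\Big)\le-\frac a{\vartheta|x|}.\qedhere
\]
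\end{proof}

Finally we recall the regularized maximum, cf.\ \cite[Chapter I, \S5]{D}. Given widths $\delta_1,\dots,\delta_N>0$, mollify $\max\{0,t_1,\dots,t_N\}$ in each variable $t_k$ with a fixed even kernel, scaled to be supported in $[-\delta_k,\delta_k]$. Call the result $\Theta$, and put $\delta_0=0$.

\begin{lemma}\label{rmax}
For convex functions $f_0,\dots,f_N$, the regularized maximum $f=f_0+\Theta(f_1-f_0,\dots,f_N-f_0)$ is convex, and $\max f_k\le f\le\max(f_k+\delta_k)$. Where $f_k+\delta_k<f_j-\delta_j$ for some $j$, it does not depend on $f_k$. Where this holds for all $k\ne j$, it equals $f_j$. Where the $f_k$ are smooth, so is $f$, and
\[
|\nabla^2f|\le\max_k|\nabla^2f_k|+C\Big(\sum_{k\ge1}\delta_k^{-1/2}|\nabla f_k-\nabla f_0|\Big)^2
\]
with $C$ independent of $N$.
\end{lemma}

\begin{proof}
The function $f$ is an average of the functions $\max_k(f_k+t_k)$ over shifts $|t_k|\le\delta_k$ of mean zero. This gives all claims except the last one. That follows from the chain rule, since $\partial_k\Theta\ge0$, $\sum_k\partial_k\Theta\le1$ and $|\partial_j\partial_k\Theta|\le C/\max\{\delta_j,\delta_k\}$.
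\end{proof}

\section{Proof of Theorems \ref{main} and \ref{flow}}\label{sec:proof}

Both theorems follow from the next proposition, whose proof occupies Sections \ref{sec:horn}--\ref{sec:integrand}.

\begin{proposition}\label{barriers}
Let $\beta\in(0,1)$, and let $E=\{\xi_1,\dots,\xi_4\}\subset\R^3$ be non-coplanar. There exist $\F$ satisfying \eqref{struct} and \eqref{growth}, equal to a quadratic polynomial outside a ball, and homogeneous Lipschitz functions $w_-\le w_0\le w_+$ on $\R^3$ such that:
\begin{itemize}
\item[(i)] $\LL_\F w_+\le0\le\LL_\F w_-$ in $\R^3$, and $w_0$ is smooth in $\R^3\setminus\{0\}$.
\item[(ii)] For each $i$ we have $w_-=w_+=\xi_i\cdot x$ on a non-empty open cone $\mathcal O_i$.
\item[(iii)] There are $r\in(0,\frac1{25})$, $c,C>0$ and, for all large $j$, Lipschitz functions $w^j_\pm$ with
\[
|w_\pm^j-w_\pm|\le Cr^j|x|,\qquad \pm\LL_\F w_\pm^j\le-c(25r)^j/|x|\quad\text{in }\R^3 .
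\]
\item[(iv)] For every $n>3$, $\F$ extends from $\R^3\times\{0\}$ to a function on $\R^n$ that satisfies \eqref{struct} and \eqref{growth} for the set $E\times\{0\}$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
After a rigid motion $E\subset\R^3\times\{0\}$. By (iv) it suffices to treat $n=3$ and to let $u$ be independent of the other variables.

Let $u_R\in W^{1,2}(B_R)$ solve \eqref{ell} with $u_R=w_+$ on $\partial B_R$. Uniqueness gives $u_R(x)=Ru_1(x/R)$. By comparison $w_-\le u_R\le w_+$, and therefore $u_{R'}\le u_R$ in $B_R$ for $R'>R$.

The function $u_1$ is Lipschitz in $B_{1/2}$. Indeed, mollify $\F$ and let $v$ be the corresponding solution, which is smooth in $B_1$. The Hessian of the integrand is constant outside some ball $B_k$. So for unit vectors $e$ the functions $(\partial_ev-k)_+$ are subsolutions of one fixed equation with constant coefficients. This bounds $\sup_{B_{1/2}}|Dv|$ by $k+C\|Dv\|_{L^2(B_1)}$, uniformly in the mollification.

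The $u_R$ are thus uniformly Lipschitz in $B_{R/2}$. As $R\to\infty$ they decrease locally uniformly to a homogeneous Lipschitz function $u$ with $w_-\le u\le w_+$. Testing with $\zeta(u_R-u_{R'})$, where $\zeta\ge0$ is a cut-off function, gives
\[
\int\zeta|Du_R-Du_{R'}|^2dx\le C(\zeta)\sup_{\operatorname{spt}\zeta}|u_R-u_{R'}| .
\]
Hence the gradients converge in $L^2_{\rm loc}$, and $u$ solves \eqref{ell}. By (ii) we have $Du=\xi_i$ on $\mathcal O_i$. Since $\nabla\F$ is injective, both $Du$ and $\nabla\F(Du)$ are discontinuous at $0$.

The function $\dist(Du,E)$ is zero-homogeneous and vanishes on $\mathcal O_1$. If it were continuous at $0$, then $Du\in E$ a.e. Euler's identity would then force $u$ to be one of the functions $\xi_i\cdot x$ on each chamber cut out by the planes $\{\xi_i\cdot x=\xi_j\cdot x\}$. A jump of $Du$ from $\xi_i$ to $\xi_j$ across a wall requires $(\nabla\F(\xi_i)-\nabla\F(\xi_j))\cdot(\xi_i-\xi_j)=0$, which strict convexity excludes. So $u$ would be linear, a contradiction.
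\end{proof}

\begin{proof}[Proof of Theorem \ref{flow}]
Take $\F$, $w_0$ and $\mathcal O_i$ from Proposition \ref{barriers}. Suppose that $u(\cdot,t_0)\le w_++\Lambda$ in $B_1$ for some $\Lambda\ge0$. By (iii), the function
\[
w_+^j(x)+Cr^j+\big(\Lambda-c(25r)^j(t-t_0)\big)_+
\]
is a supersolution of \eqref{pde} in $B_1\times(t_0,\infty)$, and it lies above $u$ on the parabolic boundary. Consequently
\[
u(\cdot,t)\le w_++2Cr^j\qquad\text{for }t\ge t_0+\frac{\Lambda}{c(25r)^j}.
\]
Apply this first with $t_0=0$ and a large index $j_0$, which is possible because the initial datum is bounded. Then apply it successively for $j>j_0$ with $\Lambda=2Cr^{j-1}$. The $j$-th waiting time is $2C(cr)^{-1}25^{-j}$, and these numbers are summable. Hence $u\le w_+$ after a finite time. In the same way $u\ge w_-$ after a finite time, and (ii) gives the claim.
\end{proof}

\section{The construction near a degenerate point}\label{sec:horn}

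In this section gradients are written $p=(s,y,z)$ and points $x=(X,Y,Z)$, with the pairing
\[
p\cdot x=sX-yY-zZ .
\]
Thus $(X,-Y,-Z)$ are the Cartesian coordinates of $x$. We set
\[
\Sigma=\{2Y+|Z|>0\},\qquad \CC=\{|y|\le2s,\ |z|\le2s\},\qquad \NN=\{y\le-3(|s|+|z|)\}.
\]
We construct a supersolution in $\Sigma$ that detaches from zero with vanishing gradient, and an integrand that is almost zero on $\NN$. The latter property will leave room for a second horn at the same point.

\begin{proposition}\label{horn}
Let $\beta\in(0,1)$. There exist $r\in(0,\frac1{25})$, $\eps_0>0$, points $B^\pm\in\CC$, a compact set $K\subset\CC$ containing $0$, and affine functions
\[
m^\pm(p)=\alpha s+(1-\kappa)y\pm\kappa z-c_0,\qquad -\tfrac12\le\alpha\le0,\quad 0<\kappa<\tfrac1{10},\quad c_0>0,
\]
such that for each $\eps\in(0,\eps_0]$ there is a convex $\Psi\in C^1(\R^3)\cap C^\infty(\R^3\setminus\{0\})$ with the following properties.
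\begin{itemize}
\item[(a)] We have $\eps|p|^2\le\Psi\le\eps|p|^2+\frac1{10}\dist(p,\NN)$ in $\R^3$, and $|\nabla^2\Psi|\le C(\eps)|p|^{-\beta}$ for $0<|p|\le1$. Moreover $\Psi\ge m^\pm+\eps_0$ on $K$.
\item[(b)] Let $S^\pm=[B^\pm,A^\pm]$, where $A^\pm-B^\pm$ is a positive multiple of a vector $T^\pm$ with $|T^\pm-(1,1,\pm1)|\le\eps_0$. Then
\[
m^\pm\ge\eps_0+\max\{m^\mp,\Psi-\eps|p|^2\}\quad\text{on }S^\pm .
\]
\item[(c)] For such $S^\pm$, let $\tilde h^\pm$ be homogeneous and Lipschitz with $|\tilde h^\pm-h_{S^\pm}|\le\eps_0|x|$. Then there are homogeneous, locally Lipschitz functions $\varphi$ and $\varphi^j$, $j\ge1$, on $\Sigma$ such that $\varphi=0$ for $X\le0$, $\varphi>0$ for $X>0$, and
\[
\big|\varphi-(\min_\pm A^\pm\cdot x)_+\big|\le C|x|,\qquad|\varphi^j-\varphi|\le Cr^j|x|,
\]
with $C=C(\beta)$. Suppose that $\F\in C^1$ is convex, that $\LL_\F\tilde h^\pm\le-c/|x|$ for some $c>0$, and that $\F=\Psi+Q$ on $K$ for a quadratic form $0\le Q\le\eps_0|p|^2$. Then, for some $c'>0$,
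\[
\LL_\F\varphi\le0,\qquad\LL_\F\varphi^j\le-c'(25r)^j/|x|\qquad\text{in }\Sigma .
\]
\end{itemize}
\end{proposition}

\begin{proof}
We choose parameters $r,\delta,\theta,a,\eps_0$ in this order, each small in terms of the previous ones. Put
\[
\mu=100r,\qquad\nu=25r^2,\qquad\D=\operatorname{diag}(r,\tfrac r4,\tfrac r4),\qquad e_k=\nu^{k/2},
\]
and fix $r$ so small that $\mu^{-\beta}\ge400$. Note that $\nu\|\D^{-1}\|=\mu$ and $\nu\|\D^{-1}\|^2=400$. For $k\ge1$ we write $i=i(k)=\lfloor(k-1)/2\rfloor$.

Call a sequence of Lipschitz functions \emph{self-similar} if $v_{j+2}=\nu\,v_j\circ\D^{-1}$. Since $\|\D\|\le1$ and $\nu\|\D^{-1}\|\le1$, such a sequence satisfies
\begin{equation}\label{ss}
|v_j(0)|+\operatorname{Lip}\big(v_j\circ\D^{i(k)}\big)\le C(e_j+e_k)\qquad\text{for all }j,k .
\end{equation}

\textbf{Step 1: Two polygonal curves.} Let $s_1=1$, $s_2=2r$, $s_{k+2}=rs_k$, and
\[
y_k=\sum_{j\ge k}2^{-j}(s_j-s_{j+1}),\qquad V_k^\pm=(s_k,y_k,\pm y_k).
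\]
Then $V^\pm_{k+2}=\D V_k^\pm$. The points $(s_k,y_k)$ and the origin lie on the graph of a convex function on $[0,1]$, which has slope $2^{-k}$ on $[s_{k+1},s_k]$. Define a self-similar sequence of affine functions by
\[
\Delta_0=(1-\mu)\big(y-y_1-(\tfrac12-2r)(s-1)\big),\qquad\Delta_1=\tfrac{\mu}{100}(s-s_2).
\]
Since $y_1\ge\frac12-r$, each $\Delta_j$ is negative at the origin. Along the graph it is a convex function of $s$ that vanishes at $s_{j+1}$. It is therefore negative for $s<s_{j+1}$ and positive for $s>s_{j+1}$. For $k\ge0$ set
\[
m_k^\pm=\sum_{j\ge k}\Delta_j+\kappa_k(\pm z-y),\qquad\kappa_0=\tfrac\mu4,\quad\kappa_1=\tfrac\mu2,\quad\kappa_{k+2}=\mu\kappa_k .
\]
Both sequences $(m_k^\pm)$ are self-similar. Summing geometric series, we find
\[
m_k^\pm=\alpha_ks+(t_k-\kappa_k)y\pm\kappa_kz-c_k,\qquad t_k=\mu^{\lceil k/2\rceil},\quad|\alpha_k|\le t_k,\quad\kappa_k\le\tfrac12t_k,\quad c_k>0,
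\]
and $\alpha_0\in[-\frac12,0]$. We take $m^\pm=m_0^\pm$. These bounds also give
\begin{equation}\label{neg}
m_k^\pm\le\tfrac16t_ky-c_k\qquad\text{on }\NN .
\end{equation}

\textbf{Step 2: Separating the edges.} Let
\[
d_1^\pm=\big(1,\tfrac12+2r,\pm(\tfrac7{10}+2r)\big),\qquad d_2^\pm=\big(1,\tfrac9{20},\pm\tfrac25\big),\qquad d_{k+2}^\pm=\D d_k^\pm .
\]
The derivative of $m_{k-1}^\pm-m_k^\pm$ in the direction $d_k^\pm$ is negative. Indeed, for $k=1$ it equals $4r(1-\mu)-5r$, for $k=2$ it equals $\frac\mu{100}-\frac1{20}(\frac\mu2-\frac{\mu^2}4)$, and the other cases follow by scaling. For $k\ge1$ put
\[
A_k^\pm=V_k^\pm+\delta d_k^\pm,\quad B_{k-1}^\pm=V_k^\pm-\delta d_k^\pm,\quad S_k^\pm=[B_k^\pm,A_k^\pm],\quad K_k^\pm=S_k^\pm+\D^{i}\overline B_\theta .
\]
Let $B^\pm=B_0^\pm$, $K_0^\pm=\{B^\pm\}$ and $K=\{0\}\cup\bigcup_{k\ge1}(K_k^+\cup K_k^-)$. All these sets lie in $\CC$. We claim that for all $j,k\ge0$
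\begin{equation}\label{dom}
m_k^\pm-v\ge c(e_j+e_k)\quad\text{on }K_k^\pm,\qquad\text{whenever }v\in\{m_j^+,m_j^-\},\ v\ne m_k^\pm .
\end{equation}

By symmetry we consider the upper sign. First let $\delta=\theta=0$, so that $z=y>0$ on $K_k^+$. There $m_j^-=m_j^+-2\kappa_jy$, and the signs of the $\Delta_j$ give $m_k^+\ge m_j^+$ for all $j$. More precisely, by scaling,
\begin{align*}
m_k^+-m_j^\pm&\ge\Delta_{k+1}\ge ce_k&&\text{if }j\ge k+2,\\
m_k^+-m_j^\pm&\ge-\Delta_j\ge ce_j&&\text{if }j\le k-2,\\
m_k^+-m_j^-&\ge2\kappa_jy\ge ce_k&&\text{if }|j-k|\le1 .
\end{align*}
By \eqref{ss} these bounds persist for small $\delta$. For $\delta=0$ the remaining differences $m_k^+-m_{k\pm1}^+$ vanish only at the common vertex. By the choice of $d_k^+$, they become positive at the displaced endpoint when $\delta>0$. Up to scaling there are only finitely many such cases. Taking $\theta$ small and using \eqref{ss} again, we obtain \eqref{dom}. Letting $j\to\infty$ we also get $m_k^\pm\ge ce_k$ on $K_k^\pm$.

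\textbf{Step 3: The function $\Psi$.} For $k=1,2$ let $\tilde h_k^\pm$ and $\psi_k^\pm$ be given by Lemma \ref{round} for $S_k^\pm$ and $\theta$. Extend $(\psi_k^\pm)$ self-similarly, and let $\tilde h_{k+2}^\pm(x)=\tilde h_k^\pm(\D x)$. Put
\[
f_k^\pm=m_k^\pm+a\psi_k^\pm,\qquad\Psi_0=\sup_{k\ge1,\,\pm}\,(f_k^\pm+ae_k)_+ .
\]
For small $a$, each $f_k^\pm$ has Lipschitz constant at most $\min\{\frac1{10},C\mu^{k/2}\}$, and $f_k^\pm+ae_k<0$ on $\NN$. For $k=1,2$ the last claim follows from \eqref{neg}, and it extends to all $k$ because $\D^{-1}\NN\subset\NN$. Hence $\Psi_0\le\frac1{10}\dist(\cdot,\NN)$, and $\Psi_0(p)=o(|p|)$ as $p\to0$.

Let $\Psi$ be the limit, as $N\to\infty$, of the regularized maxima of $f_0=\eps|p|^2$ and the $f_k^\pm$ with $1\le k\le N$, taken with widths $ae_k$. Since $f_k^\pm+ae_k\le C\mu^{k/2}|p|$, only the indices with $C\mu^{k/2}\ge\eps|p|$ matter near a point $p\ne0$. So $\Psi$ is convex and smooth away from $0$, and
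\[
\eps|p|^2\le\Psi\le\eps|p|^2+\Psi_0 .
\]
It is differentiable at $0$, and hence $C^1$. We have $|\nabla^2f_k^\pm|\le C20^k$ and $e_k^{-1}\mu^k=20^k$. If $k$ is the largest index that matters at $p$, Lemma \ref{rmax} therefore gives
\[
|\nabla^2\Psi(p)|\le C20^k\le C\mu^{-\beta k/2}\le C(\eps)|p|^{-\beta}.
\]
By \eqref{ss}, \eqref{dom} and the bound $|p|^2\le Cr^k\le Ce_k$ on $K_k^\pm$, we have for small $a$ and $\eps_0$
\begin{equation}\label{own}
\Psi=f_k^\pm\quad\text{on }K_k^\pm,\qquad k\ge1 .
\end{equation}
Together with \eqref{dom} for $j=0$, this completes the proof of (a).

By \eqref{dom} for $k=0$, we have $m^\pm\ge\eps_0+\max\{m^\mp,\Psi_0\}$ at $B^\pm$. In the direction $(1,1,\pm1)$ the function $m^\pm$ has derivative $1+\alpha\ge\frac12$, and $m^\pm-m^\mp$ has derivative $2\kappa>0$. Since $\Psi_0$ is $\frac1{10}$-Lipschitz, (b) follows.

\textbf{Step 4: The supersolution.} Let $h=Y+|Z|$, so that $|Y|+|Z|\le3h$ on $\Sigma$. Define $\vartheta_k(Y,Z)$ by $\min_\pm d_k^\pm\cdot x=r^i(X-\vartheta_k)$. Explicitly,
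\[
\vartheta_1=(\tfrac12+2r)Y+(\tfrac7{10}+2r)|Z|,\qquad\vartheta_2=\tfrac9{20}Y+\tfrac25|Z|,\qquad\vartheta_{k+2}=\tfrac14\vartheta_k .
\]
Evaluating at $(Y,|Z|)=(1,0)$ and $(-1,2)$, we find
\[
(1+4r)2^{-k}h\le\vartheta_k\le(2-4r)2^{-k}h\qquad\text{on }\Sigma .
\]
The cones
\[
U_k=\big\{x\in\Sigma:\ \vartheta_{k+1}-r2^{-k-1}h<X<\vartheta_k+r2^{-k}h\big\},\qquad k\ge0,
\]
where the upper bound is omitted for $k=0$, thus form a locally finite cover of $\Sigma\cap\{X>0\}$. Write $S_0^\pm=S^\pm$ and $\tilde h_0^\pm=\tilde h^\pm$, and let $g_k=\min_\pm h_{S_k^\pm}$ and $\tilde g_k=\min_\pm\tilde h_k^\pm$.

We verify \eqref{G}. For $k\ge1$, the cones $U_k$ and $U_{k-1}$ overlap in the slab $|X-\vartheta_k|<r2^{-k}h$. On its closure,
\[
(1+3r)2^{-k}h\le X\le(2-3r)2^{-k}h .
\]
Suppose that $Z\ge0$; the other case is symmetric. We have $(V_k^+-V_{k+1}^+)\cdot x=(s_k-s_{k+1})(X-2^{-k}h)$ and $(1,1,1)\cdot x=X-h$. So for small $\delta$ and $\eps_0$ we get $g_k=A_k^+\cdot x$ and $g_{k-1}=B_{k-1}^+\cdot x$ on the closed slab. Hence
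\[
g_k-g_{k-1}=2\delta r^i(X-\vartheta_k).
\]
This equals $2\delta r^{i+1}2^{-k}h$ on the face that bounds $U_k$, and the negative of this on the face that bounds $U_{k-1}$. On the slab, $|\tilde g_k-g_k|$ and $|\tilde g_{k-1}-g_{k-1}|$ are at most $C(\theta+\eps_0)r^i2^{-k}h$. Thus the pairs $(U_k,\tilde g_k)$ satisfy \eqref{G}.

Let $\varphi$ be the glued function, extended by zero for $X\le0$. On $U_k$ we have $X\ge(1+3r)2^{-k-1}h$. Since $y_{k+1}\le2^{-k-1}s_{k+1}$, it follows that
\[
\tilde g_k\ge s_{k+1}X-y_{k+1}h-C(\delta+\theta+\eps_0)s_{k+1}X>0 .
\]
Where $X\ge\vartheta_1+\frac r2h$ we have $\varphi=\tilde g_0$, which differs from $(\min_\pm A^\pm\cdot x)_+$ by at most $C|x|$. Elsewhere $\min_\pm T^\pm\cdot x<0$, and both functions are bounded by $C|x|$.

To define $\varphi^j$, keep only the indices $k\le2j+1$ and omit the lower bound in $U_{2j+1}$. This gives a finite cover of $\Sigma$ that satisfies \eqref{G}. Where $\varphi^j$ differs from $\varphi$, both are bounded by $Cr^j|x|$.

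Now let $\F$ be as in (c). Since $r^2\le\nu$, we have $\nu^{-i}Q(\D^ip)\le\eps_0|p|^2$. Therefore \eqref{own}, \eqref{inv} and Lemma \ref{round} give
\[
\LL_\F\tilde h_k^\pm\le-\frac{ca\nu^i}{|\D^ix|}\le-\frac{ca(25r)^i}{|x|},\qquad k\ge1 .
\]
Lemma \ref{glue} yields the claim for $\varphi^j$, and also $\LL_\F\varphi\le0$ in $\Sigma\cap\{X>0\}$. As $X\downarrow0$, both $\varphi$ and $D\varphi$ tend to zero locally uniformly in $\Sigma$. So the flux $\nabla\F(D\varphi)-\nabla\F(0)$ tends to zero as well. A cut-off in $X$ then shows that $\LL_\F\varphi\le0$ in all of $\Sigma$.
\end{proof}

\section{The piecewise linear barriers}\label{sec:pl}

By \eqref{inv}, it suffices to prove Proposition \ref{barriers} when $\xi_1,\dots,\xi_4$ are the vertices of a regular tetrahedron centered at the origin. We describe gradients by barycentric coordinates $(\lambda_1,\dots,\lambda_4)$ and write
\[
x_i=\xi_i\cdot x,\qquad\bar x=\tfrac12(x_1+x_2).
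\]
Then $\xi\cdot x=\sum\lambda_ix_i$, and $x=0$ if all four $x_i$ coincide. Permutations of the vertices act as orthogonal maps. We set
\[
\pi=(12)(34),\quad\varrho=(13)(24),\quad\tau=(24),\quad\Gamma_0=\{{\rm id},\pi,\varrho,\pi\varrho\},\quad\Gamma=\Gamma_0\cup\tau\Gamma_0 .
\]
The group $\Gamma$ is the symmetry group of the cycle $1,2,3,4$. A prime denotes the image of a point, set or function under $\pi$.

With $\kappa$ from Proposition \ref{horn}, let $\gamma=\frac{8-9\kappa}{8-7\kappa}\in(\frac12,1)$. Fix $\omega>0$ so small that
\begin{equation}\label{omega}
1-\gamma-4\omega>4\omega(4+5\omega).
\end{equation}
Put $\omega_0=\gamma\omega/4$ and $L=(\frac12,-\omega_0,\omega,\frac12+\omega_0-\omega)$, so that
\begin{equation}\label{L}
L\cdot x=\tfrac12(x_1+x_4)+\omega(x_3-x_4)+\omega_0(x_4-x_2).
\end{equation}
We also use the linear functions
\[
l(x)=(1-\omega)(x_3-\bar x)+(1+\omega)(x_4-\bar x),\qquad e(x)=(3+\gamma)(x_3-\bar x)-\omega(x_4-\bar x).
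\]
Three new parameters $\eta,\rho,\delta$ will be chosen in this order. Constants in terms of the form $C\eta$ do not depend on them.

\subsection{The limit configuration}
Let
\[
\underline W=\max\big\{\min\{x_1,L\cdot x\},\ \bar x,\ \min\{x_2,L'\cdot x\}\big\},\qquad\Omega_0=\big\{x\ne0:\max\{x_3,x_4\}\ge\underline W\big\}.
\]

\begin{lemma}\label{U}
There is an open cone $U=U'\supset\Omega_0$ such that the following hold for $x\in\overline U$.
\begin{itemize}
\item[(a)] If $x_3=x_4$, then $L\cdot x>x_1$.
\item[(b)] If $x_1=x_2$ and $x_3\ge x_4$, then $e(x)>0$.
\item[(c)] If $x_2\le\bar x$, or if $x_3\le x_4$ and $L'\cdot x\le\bar x$, then
\begin{equation}\label{sector}
x_3+x_4-2x_2+4|x_3-x_4|>0 .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
The hypotheses are closed conditions and the conclusions are open ones. So it suffices to consider $x\in\Omega_0$, where $\max\{x_3,x_4\}\ge\bar x$.

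(a) If $x_3<x_1$, then $x_3>x_2$, and \eqref{L} gives $\min\{x_1,L\cdot x\}>x_3$. This is impossible in $\Omega_0$. Hence $x_3\ge x_1$, and $L\cdot x-x_1=(\frac12-\omega_0)(x_3-x_1)+2\omega_0(x_3-\bar x)>0$.

(b) We have $e(x)=(3+\gamma-\omega)(x_3-\bar x)+\omega(x_3-x_4)>0$.

(c) The left-hand side of \eqref{sector} equals $2(\max\{x_3,x_4\}-x_2)+3|x_3-x_4|$. This is positive if $x_2\le\bar x$. In the remaining case $x_1<\bar x\le x_4$, and
\[
0\ge L'\cdot x-\bar x=(\tfrac12+\omega_0)(x_3-x_1)+\omega(x_4-x_3)
\]
gives $x_3\le x_1$. Hence $x_2-x_4\le\bar x-x_1\le x_4-x_3$, and the left-hand side of \eqref{sector} is at least $x_4-x_3>0$.
\end{proof}

By (a), the following functions are continuous on $\overline U$:
\[
G_1=\begin{cases}\min\{x_1,L\cdot x\}&\text{if }x_3\ge x_4,\\ x_1&\text{if }x_3\le x_4,\end{cases}\qquad G_2=G_1',\qquad W=\max\{G_1,\bar x,G_2\}\ge\underline W .
\]
The function $W$ replaces $\max\{x_1,x_2\}$ in the minimax inequality, and $-W(-\tau x)$ replaces $\min\{x_1,x_4\}$.

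\begin{lemma}\label{order}
There is an open cone $\VV=-\tau\VV$ such that $L\cdot x>x_1$ on $\overline\VV\cap\{x_3\ge x_4\}$, and
\[
W(x)+W(-\tau x)>0\qquad\text{for }x\in\big(\overline U\cap(-\tau\overline U)\big)\setminus\VV .
\]
\end{lemma}

\begin{proof}
The wedge $\{x_2\le x_1\le x_4\}$ is invariant under $-\tau$. By \eqref{L}, a small invariant conical neighborhood $\VV$ of it has the first property. Let $x$ lie outside the wedge. Since $W(x)\ge\bar x$ and $W(-\tau x)\ge-\frac12(x_1+x_4)$, we may assume $x_2\le x_4$. Replacing $x$ by $-\tau x$ if necessary, we then have $x_1>x_4\ge x_2$.

It now suffices to show that $G_1(x)>\frac12(x_1+x_4)$. This is clear if $x_3\le x_4$. If $x_3>x_4$, it follows from \eqref{L}.
\end{proof}

\subsection{Separating the corners}
Let
\[
M=\big(\tfrac12-\eta,\tfrac12-\eta,\eta(1-\omega),\eta(1+\omega)\big),\qquad G_0=\min\{M\cdot x,M'\cdot x\}.
\]
Then $M\cdot x=\bar x+\eta l(x)$ and $(M'-M)\cdot x=2\eta\omega(x_3-x_4)$. Define a vector $d$ by
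\begin{equation}\label{d}
d\cdot x=2(x_2-M\cdot x)+\eta e(x)=-2(x_1-M\cdot x)-\eta(4l-e)(x).
\end{equation}

\begin{lemma}\label{sep}
For small $\eta$ there is $\rho>0$ such that, for $x\in\overline U$ with $x_3\ge x_4$,
\[
G_1\ge G_0-\rho|x|\ \Longrightarrow\ d\cdot x<0,\qquad\quad G_2\ge G_0-\rho|x|\ \Longrightarrow\ d\cdot x>0 .
\]
For $x_3\le x_4$ the same holds with $d'$ in place of $d$ and with $G_1$ and $G_2$ interchanged.
\end{lemma}

\begin{proof}
By symmetry and compactness it suffices to treat $x_3\ge x_4$ and $\rho=0$. Suppose that one implication fails for unit vectors along a sequence $\eta\to0$, and let $x$ be a limit point of these vectors.

If the second implication fails, then $0\le2(x_2-M\cdot x)\le-\eta e(x)$ along the sequence. In the limit $x_1=x_2$ and $e(x)\le0$, contradicting Lemma \ref{U}(b).

If the first one fails, then $0\le2(x_1-M\cdot x)\le-\eta(4l-e)(x)$ and $L\cdot x\ge M\cdot x$ along the sequence. In the limit $x_1=x_2$, $(4l-e)(x)\le0$ and $L\cdot x\ge\bar x$. The non-zero vector $(x_3-\bar x,x_4-\bar x)$ then lies in the cone spanned by $(1,1)$ and $(\lambda_4(L),-\omega)$. However,
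\[
4l-e=(1-\gamma-4\omega)(x_3-\bar x)+(4+5\omega)(x_4-\bar x)
\]
is positive on both generators, by \eqref{omega} and $\lambda_4(L)\ge\frac14$. This is again a contradiction.
\end{proof}

We now put
\begin{gather*}
O=\{x\in U:G_2<G_0-\rho|x|\},\qquad O_+=O\cap\{x_3>x_4\},\\
A=M+\delta d,\qquad P=A+\delta^2(L-\xi_1),\\
g=\max\big\{x_1,\min\{A\cdot x,M'\cdot x\}\big\},\qquad h=h_{[L,P]} .
\end{gather*}
Lemma \ref{sep} gives $O\cup O'=U$. We call $(O,g)$, $(O_+,h)$, $(O',g')$ and $(O_+',h')$ the \emph{pieces of the edge $12$}. Their images under $\varrho$ are the pieces of the edge $34$.

\begin{proposition}\label{pl}
If first $\eta$ and then $\delta$ is small enough, the following hold.
\begin{itemize}
\item[(a)] Inequality \eqref{sector} holds on $\overline O$.
\item[(b)] Each piece of the edge $12$ is at least $W-C\eta|x|$ on the closure of its domain. In $\VV$, each of $h,g',h'$ is at least $x_1+c|x|$ on its domain.
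\item[(c)] The domains of the eight pieces cover $\R^3\setminus\{0\}$, and \eqref{G} holds.
\end{itemize}
\end{proposition}

\begin{proof}
On $\overline O$ we have $G_2\le\bar x+C\eta|x|$. So (a) follows from Lemma \ref{U}(c) by compactness.

On the closures of their domains, $g$ and $h$ are at least $\max\{G_1,G_0-C\delta|x|\}$, and $G_2\le G_0$ there. Together with the symmetric statement for $g'$ and $h'$, this gives the first part of (b). In $\VV\cap U$ we have $G_1=x_1$. There $h\ge L\cdot x\ge x_1+c|x|$ on $O_+$, while $g'$ and $h'$ are at least $G_0-C\delta|x|\ge x_1+(\rho-C\delta)|x|$ on their domains. This proves (b).

If $x\notin\Omega_0$, then $\underline W(\varrho x)\le\max\{x_3,x_4\}<\underline W(x)\le\max\{x_1,x_2\}$, so that $\varrho x\in\Omega_0$. Hence $U\cup\varrho U=\R^3\setminus\{0\}$. By symmetry it remains to check \eqref{G} on $\partial O$ and $\partial O_+$. There are four cases.

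\emph{Case 1: $x\in\partial U$.} Here $W\ge\max\{x_3,x_4\}+c|x|$, with $c$ independent of $\eta$. The point $x$ lies in $\varrho O$ or $\varrho O'$, and the corresponding piece is at most $\max\{x_3,x_4\}+C\eta|x|$. Now apply (b).

\emph{Case 2: $x\in O$ and $x_3=x_4$.} This concerns only $h$. By Lemma \ref{U}(a) we have $L\cdot x>x_1$, hence $P\cdot x>A\cdot x$ and $h>g$.

In the two remaining cases $x\in\partial O\cap U$. Then $G_2=G_0-\rho|x|$ and $x\in O'$.

\emph{Case 3: $x_3\ge x_4$.} Here $G_2=x_2$, so $g'=\min\{A'\cdot x,M\cdot x\}$ for small $\delta$. By Lemma \ref{sep} we have $d\cdot x\ge c|x|$, so both $A\cdot x$ and $P\cdot x$ exceed $M\cdot x$. Moreover $M'\cdot x>M\cdot x$ if $x_3>x_4$. If $x_3=x_4$, then $d'\cdot x<0$ and so $M'\cdot x>A'\cdot x$. Hence $g'<g$ and $g'<h$.

\emph{Case 4: $x_3<x_4$.} This concerns only $g$. If $x_2\le L'\cdot x$, then $G_2=x_2$ and $g'\le A'\cdot x$. Otherwise $G_2=L'\cdot x$ and $h'=P'\cdot x<A'\cdot x$. Since $x\in O_+'$, it suffices to prove $A'\cdot x<g(x)$. Lemma \ref{sep} gives $d'\cdot x<0$, that is, $A'\cdot x<M'\cdot x$. Finally, consider
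\[
(A-A')\cdot x=2\eta\omega(x_4-x_3)+\delta(d-d')\cdot x
\]
on the closed cone $\{x\in\overline U:G_2\ge G_0-\rho|x|,\ x_3\le x_4\}$. Where the first term vanishes, $(d-d')\cdot x>0$ by Lemma \ref{sep}. So the sum is positive on this cone for small $\delta$.
\end{proof}

\section{The integrand}\label{sec:integrand}

\begin{proof}[Proof of Proposition \ref{barriers}]
We keep the notation of Section \ref{sec:pl}. In Steps 1 and 2 we reduce $\eta$, and then $\delta$, where necessary.

\textbf{Step 1: Coordinates at $\xi_1$.} Define affine coordinates $p(\xi)=(s,y,z)$ by
\[
s=\frac{1-\lambda_1}{\frac12+\eta},\qquad y=s+\frac8\omega\Big(s-\frac{\lambda_3+\lambda_4}{2\eta}\Big),\qquad z=\frac{\lambda_4-\lambda_3}{2\eta\omega}.
\]
Then $p(\xi_1)=0$, $p(M)=(1,1,1)$ and $p(M')=(1,1,-1)$, and $p(\xi_2)$ is a positive multiple of $(1,1+\frac8\omega,0)$. A computation gives $(\xi-\xi_1)\cdot x=sX-yY-zZ$ with
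\begin{equation}\label{XYZ}
\begin{gathered}
X=a_1(x_2-x_1)+a_2(x_3+x_4-2x_1),\\
Y=\tfrac{\eta\omega}8(x_3+x_4-2x_2),\qquad Z=\eta\omega(x_3-x_4),
\end{gathered}
\end{equation}
where $a_2=\eta(1+\frac\omega8)$ and $a_1=\frac12+\eta-2a_2>a_2$. Thus $\Sigma$ is the set \eqref{sector}, and $\overline O\subset\Sigma$.

We have $p(\xi)\in\NN$ as soon as $8(\lambda_3+\lambda_4)-3|\lambda_3-\lambda_4|\ge C\eta|s|$. On the orbit $\Gamma L$ the left-hand side is at least $5\omega-11\omega_0>0$. If $p(\xi)\in\CC$, then $|\lambda_3|+|\lambda_4|+|\lambda_2-\frac s2|\le C\eta s$. For small $\eta$ it follows that
\begin{equation}\label{inN}
\begin{aligned}
p(\tau\xi)&\in\NN&&\text{whenever }p(\xi)\in\CC,\\
p(\xi)&\in\NN&&\text{for }\xi\in(E\cup\Gamma M\cup\Gamma L)\setminus\{\xi_2,M,M'\}.
\end{aligned}
\end{equation}

\textbf{Step 2: Affine functions.} By \eqref{d}, the derivatives of $\lambda_3$ and $\lambda_4$ in the direction $d$ are
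\begin{equation}\label{dl}
\eta(1+\gamma+2\omega)\qquad\text{and}\qquad-\eta(2+3\omega).
\end{equation}
In view of \eqref{omega}, the function $\lambda_3+\gamma\lambda_4$ increases strictly from $M$ to $A$. It also increases strictly from $A$ to $P$. Choose $c_*$ strictly between its values at $A$ and $P$, and set
\[
m=c_*-\lambda_3-\gamma\lambda_4,\qquad m_*=c_*-N\big(\alpha+(1-\kappa)(1+\tfrac8\omega)\big)s,\qquad N=\frac{2\eta\omega}{8-7\kappa}.
\]
Then $0<m(A)<m(M)\le C\delta$ and $m(P)<0$. The definition of $\gamma$ gives
\begin{equation}\label{match}
m=m_*+N(m^+\circ p+c_0),\qquad m'=m_*+N(m^-\circ p+c_0).
\end{equation}
We also need the convex, $\tau$-invariant function
\[
H(\xi)=m_*(\xi)+\tfrac N{10}\big(\dist(p(\xi),\NN)+\dist(p(\tau\xi),\NN)\big).
\]
It satisfies
\begin{equation}\label{H}
H\le-\tfrac N4\ \text{ on }\Gamma M\cup\Gamma L,\qquad H<c_*\ \text{ at }\xi_2,\xi_3,\xi_4 .
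\end{equation}
To see this, we use \eqref{inN}, \eqref{match} and $\dist(p,\NN)\le|p|$. At $M$, $M'$ and their images under $\tau$ we have $H\le C\delta-\frac N2+\frac{\sqrt3}{10}N$. At the other points of $\Gamma M\cup\Gamma L$ we have $s\ge1-2\eta$, so that $H=m_*\le C\delta-\frac N2+C\eta N$. At $\xi_2$ we have $c_*-m_*\ge\frac N2|p|$, and $\xi_4$ is symmetric to $\xi_2$. At $\xi_3$ we have $H=m_*<c_*$.

The function $H$ has four images under $\Gamma$. The function $m$ has eight, namely $c_*-\lambda_i-\gamma\lambda_j$ with $i,j$ adjacent in the cycle. Those that do not involve $\lambda_1$ are $m$, $m'$, $m\circ\tau$ and $m'\circ\tau$. Let $\mathcal R$ consist of the other four, the three images of $H$ different from $H$, and the zero function. Then:
\begin{itemize}
\item[(A)] Every function in $\mathcal R$ is less than $m$ on $[\xi_1,A]$ and less than $m'$ on $[\xi_1,M']$.
\item[(B)] All images of $m$ and of $H$ are negative on $[L,P]$.
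\end{itemize}
By convexity it suffices to check the endpoints. For the images of $H$ we use \eqref{H}, together with $|A-M|+|P-M|\le C\delta$ and $m(\xi_1)=m'(\xi_1)=c_*>0$. The images of $m$ that involve $\lambda_1$ are less than $c_*$ at $\xi_1$. Those that involve $\lambda_1$ or $\lambda_2$ are negative at $A$, $M'$ and $P$, because $c_*\le C\eta$. Further, $m'(P)<m(P)<0$. Finally, at $L$ we have $\lambda_i+\gamma\lambda_j\ge\frac34\gamma\omega>c_*$.

\textbf{Step 3: Inserting the horns.} From now on $\eta$ and $\delta$ are fixed. We apply Proposition \ref{horn} in the coordinates $p/\ell$, with a small $\ell>0$. Let $\hat B^\pm=p^{-1}(\ell B^\pm)$ and $\hat K=p^{-1}(\ell K)$. To each of the following sets we attach the function next to it:
\begin{align*}
\hat S^+&=[\hat B^+,A],&\hat m^+&=m-N\ell c_0,\\
\hat S^-&=[\hat B^-,M'],&\hat m^-&=m'-N\ell c_0,\\
\hat S^0&=[L,P],&\hat m^0&=0,\\
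\hat K&\cup\tau\hat K,&T(\xi)&=m_*(\xi)+N\ell\big(\Psi(p(\xi)/\ell)+\Psi(p(\tau\xi)/\ell)\big).
\end{align*}
By \eqref{match} we have $\hat m^\pm=m_*+N\ell\,m^\pm(p/\ell)$. Moreover $m_*\le T\le H+C(\ell)\eps|\xi-\xi_1|^2$. Since $\delta$ and $\ell$ are small, the segments $\ell^{-1}p(\hat S^\pm)$ are admissible in Proposition \ref{horn}(b).

Taking images under $\Gamma$, we obtain $24$ segments and four compact sets, each with its own function. We claim that, for small $\ell$,
\begin{equation}\label{expose}
\begin{gathered}
\text{on each of these $28$ sets, its own function exceeds every different function}\\
\text{of the list by a positive margin that is independent of small $\eps$.}
\end{gathered}
\end{equation}
For $\hat S^0$ this follows from (B). By symmetry it remains to consider $\hat S^\pm$ and $\hat K$. On these sets $p\in\CC$, so $p\circ\tau\in\NN$ by \eqref{inN}. Hence
\begin{equation}\label{partner}
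\Psi(p(\tau\xi)/\ell)=\eps|p(\tau\xi)/\ell|^2\qquad\text{and}\qquad\hat m^\pm\circ\tau\le m_*-N\ell c_0
\end{equation}
there. Parts (a) and (b) of Proposition \ref{horn} now give the required inequalities among $\hat m^+$, $\hat m^-$ and $T$. By \eqref{partner}, the functions $\hat m^\pm\circ\tau$ lie below $T$. All remaining functions are handled by (A) for small $\ell$, because $\hat S^+$, $\hat S^-$ and $\hat K$ tend to $[\xi_1,A]$, $[\xi_1,M']$ and $\{\xi_1\}$ as $\ell\to0$.

\textbf{Step 4: Breaking the ties.} Some segments still have the same function. First, $\hat m^+$ belongs to both $\hat S^+$ and $\pi\hat S^-$. By \eqref{dl}, the point $A$ does not lie in the plane $\{(1+\omega)\lambda_3=(1-\omega)\lambda_4\}$ through $\xi_1$, $\xi_2$ and $M$. So $[\xi_1,A]$ and $[\xi_2,M]$ are disjoint, and so are $\hat S^+$ and $\pi\hat S^-$ for small $\ell$. The same holds for the images of this pair.

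Second, the zero function belongs to all eight images of $\hat S^0$. On $\hat S^0$, the function $\lambda_1-\frac12\lambda_3$ exceeds its three other images under $\Gamma$. Indeed, this holds at $M$, hence at $P$, and it holds at $L$ because $3\omega_0<\omega$. We replace $\hat m^0$ by a small positive multiple of $\lambda_1-\frac12\lambda_3$, and change its images accordingly. Only the pairs $\sigma\hat S^0$, $\sigma\tau\hat S^0$ with $\sigma\in\Gamma_0$ then remain tied. Since we are in $\R^3$, an arbitrarily small translation of $\sigma\tau\hat S^0$ makes the two segments disjoint.

For each tied pair, choose an affine function that is positive on one segment and negative on the other. Add a small multiple of it to the function of the first segment. Now \eqref{expose} holds with $28$ distinct functions. We write $m_S$ for the affine function of the segment $S$.

\textbf{Step 5: Definition of $\F$.} Apply Lemma \ref{round} to the $24$ segments, with $\theta$ so small that \eqref{expose} remains true on the sets $S^\theta$. Then choose $a$ so small that it remains true with $m_S+a\psi_S$ in place of $m_S$. Choose $C_0$ so large that on each of the $28$ sets $|\xi|^2-C_0+1$ lies below the function of that set. Finally take $\eps$ small.

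Let $\F_1$ be the regularized maximum, with small widths, of the $24$ functions $m_S+a\psi_S$, the four images of $T$, and $|\xi|^2-C_0$. Put
\[
\F=\F_1+\eps|\xi|^2 .
\]
By Lemma \ref{rmax} and Proposition \ref{horn}(a), $\F$ satisfies \eqref{struct} and is a quadratic polynomial outside a ball, and $\F/(2\eps)$ satisfies \eqref{growth}. This constant factor does not affect the rest of the argument.

For (iv), write the points of $\R^n$ as $(\xi,\zeta)$. Replace $\eps|p|^2$ by $\eps(|p|^2+|\zeta|^2)$ in the definition of $\Psi$, and $|\xi|^2$ by $|\xi|^2+|\zeta|^2$ in the present step. Let all other functions be independent of $\zeta$. In Step 3 of the proof of Proposition \ref{horn}, only the indices with $C\mu^{k/2}\ge\eps|(p,\zeta)|$ now matter. The same argument therefore gives smoothness outside $E\times\{0\}$, differentiability, and the Hessian bound.

\textbf{Step 6: The barriers.} On $S^\theta$ we have $\F=m_S+a\psi_S+\eps|\xi|^2$. Thus $\LL_\F\tilde h_S\le-c/|x|$ for all $24$ segments. On $\hat K$ we have $\F=T+\eps|\xi|^2$. By \eqref{partner}, this is an affine function plus $N\ell(\Psi+Q)(p/\ell)$, where $Q$ is a quadratic form with $0\le Q\le C(\ell)\eps|p|^2$.

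Hence Proposition \ref{horn}(c) applies, with $\tilde h^\pm=\ell^{-1}(\tilde h_{\hat S^\pm}-x_1)$. By \eqref{inv}, the function
\[
\Phi=x_1+\ell\varphi(X,Y,Z)
\]
is a supersolution in $\Sigma\supset\overline O$. It satisfies $|\Phi-g|\le C\ell|x|$ and $\Phi\ge x_1$, with equality exactly for $X\le0$.

In Proposition \ref{pl} we replace $g$ by $\Phi$ and $h$ by $\tilde h_{\hat S^0}$, and likewise for the images under $\Gamma_0$. For small $\ell$ and $\theta$, all assertions of that proposition persist. Lemma \ref{glue} then gives a homogeneous Lipschitz supersolution $w_+$ in $\R^3\setminus\{0\}$. The origin is removable because the flux is bounded.

In the same way, the images under $\tau\Gamma_0$ give a supersolution $w^*$. The small translations of Step 4 do not affect the argument. Then $w_-(x)=-w^*(-x)$ is a subsolution. Using $\varphi^j$ in place of $\varphi$, for large $j$, we obtain (iii).

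\textbf{Step 7: Ordering.} Let $w_{12}$, on $U$, be the minimum of those modified pieces of the edge $12$ whose domains contain the given point. Define $w_{34}$ on $\varrho U$ likewise. Then $w_+$ is the minimum of those of $w_{12},w_{34}$ that are defined. Similarly $w_-$ is the maximum of two functions $w_{14}$ and $w_{23}$. Here $w_{14}$ is defined on $-\tau U$, and $-w_{14}(-\tau x)$ has the same properties as $w_{12}(x)$.

Consider the common domain of $w_{12}$ and $w_{14}$. Outside $\VV$, Lemma \ref{order} and Proposition \ref{pl}(b) give $w_{12}>w_{14}$, since $\eta$ is small. In $\VV$, Proposition \ref{pl}(b) and $\Phi\ge x_1$ give
\[
w_{12}\ge x_1\ge w_{14}.
\]
Moreover, $w_{12}(x)=w_{14}(x)$ is possible only if both equal $x_1$ and
\begin{equation}\label{contact}
X(x)\le0\le X(\tau x).
\end{equation}
The group $\Gamma_0$ maps the pair of edges $(12,14)$ to the pairs $(12,23)$, $(34,23)$ and $(34,14)$. So the same reasoning applies to all four pairs, and $w_-\le w_+$.

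The point with $(x_1,\dots,x_4)=(0,-1,0,1)$ is fixed by $-\tau$, lies in $O$, and has $X<0$. Near it we therefore have $w_+\le x_1\le w_-$. This gives (ii) for $i=1$, and the other cases follow by symmetry.

It remains to find $w_0$. Suppose that $w_+(x)=w_-(x)$ at some $x\ne0$. We claim that only one of the four pairs attains this value. Otherwise two pairs with a common edge attain it, and by symmetry we may take them to be $(12,14)$ and $(12,23)$. Then $x_1=x_2$, and \eqref{contact} holds at both $x$ and $\pi x$. With $t_i=x_i-x_1$, formula \eqref{XYZ} gives
\[
t_3+t_4\le0,\qquad a_1t_4+a_2t_3\ge0,\qquad a_1t_3+a_2t_4\ge0 .
\]
Since $a_1>a_2>0$, this forces $t_3=t_4=0$, that is, $x=0$. The claim follows.

Consequently, near a point where $w_-=w_+$, one of the linear functions $x_i$ lies between $w_-$ and $w_+$. Near any other point of $\partial B_1$, a constant does. A partition of unity on $\partial B_1$, followed by homogeneous extension, yields $w_0$.
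\end{proof}

\end{document}
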